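# The Factorisation Problem for Multivariate Sparse Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider how a complex polynomial with a bounded number of terms can factorise as its exponents vary. We prove a conjecture of Amoroso and Sombra, according to which every irreducible factor other than a binomial comes from a factorisation in bounded degree.

More precisely, substitute arbitrary monomials for the variables of a Laurent polynomial $F$. We show that, once binomials are discarded, the factorisation of the result is a specialisation of that of $F(x^M)$, where the matrix $M$ lies in a finite set depending only on the degree and the number of variables of $F$.

It follows that each non-binomial irreducible factor of a polynomial with $n$ terms can be multiplied by binomials so as to have a number of terms bounded in terms of $n$ alone.

## 1 Introduction

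The *factorisation problem* for sparse polynomials asks to what extent the factors of a polynomial with few terms again have few terms. Schinzel [13], settling a conjecture of Rényi and Erdős, showed that a bound on the number of terms of $g^2$ gives one for $g$. Later work [16, 5, 1] describes the factorisation of a sparse polynomial in which one variable occurs with bounded degree. Here we allow all exponents to be unbounded.

Let $x=(x_1,\dots,x_n)$ and $t=(t_1,\dots,t_k)$. For $A\in\mathbb Z^{n\times k}$, let $t^A$ be the tuple of monomials whose exponents are the rows of $A$. For a non-zero complex Laurent polynomial $f$, let $f^\flat$ be $f$ with its irreducible binomial factors removed. It is defined up to a unit.

**Problem 1** (Amoroso and Sombra [1, Conjecture 1.5]). Given $F\in\mathbb C[x^{\pm1}]$ and $k\ge2$, is there a finite set $\Omega\subset\mathbb Z^{n\times n}$ such that every $A\in\mathbb Z^{n\times k}$ can be written as $A=MB$, with $M\in\Omega$ and $B$ integral, in such a way that $P(t^B)^\flat$ is $1$ or irreducible for each irreducible factor $P$ of $F(x^M)$?

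We give a positive answer, with a set $\Omega$ that depends neither on $k$ nor on the coefficients of $F$. We say that $F$ has *degree at most $d$* if its exponents lie in $[-d,d]^n$.

**Theorem 2.** *For all $n,d$ there is a finite set $\Omega\subset\mathbb Z^{n\times n}$ such that every $A\in\mathbb Z^{n\times k}$ can be written as $A=MB$, with $M\in\Omega$ and $B\in\mathbb Z^{n\times k}$, so that the following holds. Let $F$ have degree at most $d$, let $F(t^A)\ne0$, and let $F(x^M)=\prod P^{e_P}$ be the factorisation into irreducibles. Then*
$$F(t^A)^\flat=\prod_P\big(P(t^B)^\flat\big)^{e_P},$$
*and the polynomials $P(t^B)^\flat$ are pairwise coprime. Each is irreducible if the Newton polytope of $P(t^B)$ has dimension at least two, and is $1$ otherwise.*

**Corollary 3.** *For every $n$ there is $C(n)$ such that each non-zero $f\in\mathbb C[t^{\pm1}]$ with at most $n$ terms has at most $C(n)$ non-binomial irreducible factors, counted with multiplicity. Each of them equals $g^\flat$ for a divisor $g$ of $f$ with at most $C(n)$ terms.*

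*For fixed $n$ and rational coefficients, the number of these factors and their multiplicities can be computed in polynomial time, with exponents given in binary.*

Our proof is by contradiction and gives no explicit value for $C(n)$.

The starting point is the method of Baier et al. [3] for the parametric Orbit Problem. They regard an equation with varying exponents as the intersection of a fixed variety with a varying subgroup of a torus. They then combine height comparisons with theorems of Bombieri, Masser, and Zannier on intersections of excessive dimension.

In our setting a factor of $F(t^B)$ is a curve $H$ in the intersection of $\{F=0\}$ with a two-dimensional subtorus. Unless the factor is a binomial, any further equation of bounded degree on $H$ produces such an unlikely intersection. A comparison of heights turns this into a quantitative statement: the subtorus is tangent to the hypersurface at only a negligible number of points of $H$ (Section 5).

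We then translate the subtorus along a one-parameter subgroup. The curve $H$ follows this motion with few singularities, and many of its branches at infinity follow it over a large annulus. A second factor would leave room for an auxiliary polynomial that vanishes along $H$ to a higher order than these annuli permit (Section 6).

### Related work

The closest result is that of Amoroso and Sombra [1, Theorem 1.3], who treat $F(\tau^{\alpha_1},\dots,\tau^{\alpha_n},z)$ over $\mathbb C(\tau)$, so that the degree in $z$ is fixed. It rests on the toric Bertini theorem of Zannier [16] and of Fuchs, Mantova, and Zannier [5], which we also use. To our knowledge Problem 1 has remained open. It is motivated by Schinzel's conjecture on univariate polynomials over $\mathbb Q$ [12], which we neither use nor prove.

Algorithms such as those of [2, 8] find the factors of small degree of a sparse polynomial. Corollary 3 concerns factors of any degree.

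Two of our techniques are borrowed. Section 5 adapts the variational proof of equidistribution due to Szpiro, Ullmo, and Zhang [14], in the form based on Siu's inequality introduced by Yuan [15]. Section 6 follows the usual scheme of transcendence proofs, with an auxiliary polynomial and a Schwarz lemma.

## 2 Preliminaries

Polynomials are complex Laurent polynomials unless stated otherwise, and factors are counted up to units. Exponents are row vectors, so the substitution $x=t^B$ sends $x^m$ to $t^{mB}$. We call $B$ *$R$-free* if $mB\neq0$ for all $m\in\mathbb Z^n$ with $0<|m|_\infty\le R$.

### 2.1 Stable polynomials

An irreducible polynomial is a binomial exactly when its Newton polytope is a segment. If $P$ is irreducible and $M$ is non-singular, the factors of $P(x^M)$ are permuted transitively by the kernel of $x\mapsto x^M$. In particular, they are non-binomial if $P$ is.

We call $P$ *stable* if $P(x^M)$ is irreducible for every non-singular integer matrix $M$. The following lemma goes back to Gourin [7]. A proof is given in Appendix A.

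**Lemma 4.** *For all $n,d$ there is $e\ge1$ such that, for every non-zero $F$ of degree at most $d$, the non-binomial irreducible factors of $F(x_1^e,\dots,x_n^e)$ are stable.*

### 2.2 Intersections with subtori

The first result we quote is due to Zilber [17] and to Bombieri, Masser, and Zannier [4]. We use its version for families.

**Theorem 5** ([9, Theorem 4.6]). *For each constructible family of subvarieties $Y\subset\mathbb G_m^n$ there is a finite set of non-trivial characters with the following property. If $T$ is a coset of a subtorus and $V$ is a component of $Y\cap T$ with $\dim V>\dim Y+\dim T-n$, then one of these characters is constant on $V$.*

**Lemma 6.** *For all $n,d$ there is $R$ such that the following hold for every $R$-free $B$ and all polynomials of degree at most $d$.*

1. *If the common zero set $Y$ of some such polynomials has codimension at least two, then $t\mapsto t^B$ maps no non-binomial irreducible hypersurface into $Y$.*
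2. *If $P,Q$ are distinct irreducibles, then $P(t^B)^\flat$ is squarefree and coprime to $Q(t^B)^\flat$.*
3. *If $P$ is irreducible and the Newton polytope of $P(t^B)$ has dimension at least two, then $P(t^B)^\flat\ne1$.*

*Proof.* Let $T$ be the image of $t\mapsto t^B$. The image of an irreducible hypersurface has dimension at least $\dim T-1$, which exceeds $\dim Y+\dim T-n$. If this image lies in $Y$, then by Theorem 5 some $t^{mB}$, with $m\ne0$ bounded, is constant on the hypersurface. Since $mB\neq0$, the hypersurface is binomial. This proves (1), and with it the coprimality in (2).

For squarefreeness, choose a column $\beta$ of $B$ such that $m\beta$ is not constant on the support of $P$. The polynomial $\sum_i\beta_ix_i\,\partial P/\partial x_i$ is supported within the support of $P$ and is not a scalar multiple of $P$. Hence it is coprime to $P$. Its specialisation vanishes on every repeated factor of $P(t^B)$, so (1) applies.

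Part (3) is elementary and is proved in Appendix A. ∎

The second result is the toric Bertini theorem [16, Theorem 3], with the uniformity provided by [5, Addendum to Theorem 1.5].

**Theorem 7.** *For all $n,d$ there is $R$ with the following property. Let $\Phi\in\mathbb C[x^{\pm1}][s]$ have degree at most $d$, and suppose that $\Phi(x_1^e,\dots,x_n^e,s)$ is irreducible in $\mathbb C(x)[s]$ for all $e\geq1$. Then $\Phi(\tau^\alpha,s)$ is irreducible in $\mathbb C(\tau)[s]$ for every $R$-free $\alpha\in\mathbb Z^{n\times1}$.*

The references take $\Phi$ monic in $s$. If its leading term is $F_b(x)s^b$, we apply them to $F_b^{b-1}\Phi(x,s/F_b)$ and note that $F_b(\tau^\alpha)\ne0$ when $R$ is large.

### 2.3 Heights on curves

Let $g\in\mathbb C[t_1^{\pm1},t_2^{\pm1}]$ be irreducible, and let $K$ be the function field of $\{g=0\}$. We normalise the places $v$ of $K$ to have value group $\mathbb Z$ and put $|z|_v=\exp(-v(z))$. The product formula says that $\sum_v\log|z|_v=0$ for $z\in K^*$. Non-zero complex numbers have absolute value $1$, so $\exp(z)$ and $\log(1+z)$ converge for $|z|_v<1$.

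For a two-dimensional lattice polygon $\Pi$, put
$$\|t\|_v=\max_{m\in\Pi\cap\mathbb Z^2}|t^m|_v,\qquad \deg_\Pi g=\sum_v\log\|t\|_v .$$
Thus $\deg_\Pi g$ is the degree of the curve in the projective embedding given by the lattice points of $\Pi$.

## 3 The Restrictions in Corollary 3 are Necessary

**Example 8.** For $N\geq2$, the four-term polynomial $(t_1-1)-t_2(t_1^N-1)$ has the irreducible factor $1-t_2(1+t_1+\dots+t_1^{N-1})$. So a factor need not be sparse until it is multiplied by binomials.

**Example 9.** In characteristic $p$, the Moore determinant $\det(t_i^{q^{j-1}})_{1\le i,j\le3}$, with $q$ a power of $p$, has six terms. It is the product of all linear forms over $\mathbb F_q$, up to scalars, and $(q-1)^2$ of these are non-binomial. So characteristic zero is needed.

## 4 Factorisation of Sparse Polynomials: Overview of Proof

The substance of Theorem 2 is contained in the following lemma.

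**Lemma 10.** *For all $n,d$ there is $R$ such that, if $F$ is stable of degree at most $d$ and $B$ is $R$-free, then $F(t^B)$ has at most one non-binomial irreducible factor.*

In this section we deduce the results of the introduction from Lemma 10, and then prepare its proof, which occupies Sections 5 and 6.

### 4.1 Reduction to stable polynomials

*Proof of Theorem 2.* We argue by induction on $n$. The case $n=1$ is trivial. Take $e$ from Lemma 4, and let $R$ be large in terms of $n,d,e$.

Suppose that $mA=0$ with $0<|m|_\infty\le R$. Then $A=M_mA'$, where the columns of $M_m\in\mathbb Z^{n\times(n-1)}$ are a fixed basis of the lattice orthogonal to $m$. The polynomial $F(x^{M_m})$ has bounded degree and $n-1$ variables. We apply the induction hypothesis to it and pad the resulting matrices with zeros.

Now suppose that $A$ is $R$-free, and put
$$\Lambda=\{m\in\tfrac1e\mathbb Z^n: mA\in\mathbb Z^k\}.$$
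There are finitely many possible lattices $\Lambda$, and we fix a basis of each. Let the basis of $\Lambda$ form the rows of $M^{-1}$, and put $B=M^{-1}A$. Both $M$ and $B$ are integral. In this basis, $F\in\mathbb C[\Lambda]$ becomes $F(x^M)$, and the substitution becomes $x=t^B$. For $R$ large, Lemma 6 applies to $B$ and the factors of $F(x^M)$.

It remains to show that $P(t^B)$ has at most one non-binomial factor when $P$ is an irreducible factor of $F$ in $\mathbb C[\Lambda]$. We may assume that $P$ is non-binomial. In $\mathbb C[\frac1e\mathbb Z^n]$ it splits into stable factors $P_i$, which are permuted transitively by the characters of $\frac1e\mathbb Z^n/\Lambda$. By Lemma 10, the image of each $P_i$ in $\mathbb C[\frac1e\mathbb Z^k]$ has at most one non-binomial factor.

By the definition of $\Lambda$, the group $\frac1e\mathbb Z^n/\Lambda$ embeds in $\frac1e\mathbb Z^k/\mathbb Z^k$. So all its characters extend to the latter group. The characters of $\frac1e\mathbb Z^k/\mathbb Z^k$ therefore act transitively on the non-binomial factors of $P(t^B)$ in $\mathbb C[\frac1e\mathbb Z^k]$. Two distinct non-binomial factors in $\mathbb C[\mathbb Z^k]$ would give two orbits. ∎

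*Proof of Corollary 3.* Write $f=F(t^A)$ with $F=c_1x_1+\dots+c_nx_n$. The polynomials $F(x^M)$ have bounded degree, so they have boundedly many factors, each with boundedly many terms. This gives the first assertion.

For fixed $n$, the preceding proof finds $M$ and $B$ by testing a fixed finite list of linear relations and congruences on $A$. We then factor $F(x^M)$ over $\overline{\mathbb Q}$ and compute the dimension of the Newton polytope of each $P(t^B)$. All of this takes polynomial time. ∎

### 4.2 Reduction to two variables

Suppose from now on that Lemma 10 fails for some $n,d$. For each $N$ we then have a stable $F$, an $N$-free $B$, and distinct non-binomial irreducible factors $g,g'$ of $F(t^B)$. We suppress the index $N$ and pass to subsequences freely.

We may assume that the support of $F$ is constant. After a unimodular change of coordinates, and after discarding unused variables, we may also assume that its Newton polytope has dimension $n$.

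We claim that we may take $k=2$. Choose $V\in\mathbb Z^{k\times2}$ such that $BV$ is $N$-free and the Newton polytopes of $g,g'$ have two-dimensional images under $m\mapsto mV$. These conditions exclude only a proper Zariski closed set of matrices. Let $T\subset\mathbb G_m^k$ be the image of $\tau\mapsto\tau^V$.

No one-dimensional subtorus $T_1\subset T$ stabilises $\{g=0\}$. Hence the cosets of $T_1$ contained in $\{g=0\}$ fill a closed set of dimension at most $k-2$. Its image in $\mathbb G_m^k/T$ has dimension at most $k-3$. There are countably many $T_1$, so for very general $\gamma\in\mathbb G_m^k$ the non-unit $g(\gamma\tau^V)$ has no binomial factor. The same holds for $g'$.

The two polynomials so obtained are coprime, since $\{g=g'=0\}$ meets a general coset of $T$ in a finite set. Replacing $F$ by $F(\gamma^Bx)$ and $B$ by $BV$ proves the claim.

Now $B$ has rank two, because $F(t^B)$ has a non-binomial factor. If $n=2$ this contradicts stability. Hence $r:=n-2\ge1$.

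### 4.3 A model of the hypersurface

Let $\Pi$ be the Newton polygon of $F(t^B)$. Order $g,g'$ so that
$$a:=\deg_\Pi g\le\deg_\Pi g'.$$
Let $K$ be the function field of $\{g=0\}$, and let $H$ be its smooth projective curve. For a place $v$ of $K$, let $\ell_v\in\mathbb Z^n$ be the column of valuations of the coordinates of $t^B$. Write $|\ell_v|$ for its $1$-norm and put
$$h=\sum_v|\ell_v|>0.$$
We have $\sum_v\ell_v=0$, and the Newton polytope of $F$ lies between two cubes. It follows that
$$c\,h\le a\le C\,h. \tag{1}$$
Here and below, $c$ and $C$ denote positive constants independent of $N$.

Put $X=\{F=0\}$ and $L=\{u\in\mathbb C^n:uB=0\}$, so that $\dim X=r+1$ and $\dim L=r$. The pairs $(F,L)$ are points of a variety of finite type. After passing to a subsequence, they lie in an irreducible subvariety $\Gamma$, and each proper closed subset of $\Gamma$ contains only finitely many of them.

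Any construction of finite type over the geometric generic point of $\Gamma$ spreads out over a finite cover of a dense open subset. It therefore specialises to all large $N$, with constant degrees, orders of vanishing and intersection numbers. We call the resulting objects *fixed*. Lemma 6(1) gives the following.

> **(∗)** For large $N$, the curve $H$ maps to any fixed birational projective model of $X$, and its image is not contained in any fixed proper closed subset of that model.

By resolution of singularities, there is a fixed smooth projective model $W$ of $X$ on which each $x_i$ is a morphism to $\mathbb P^1$. We may assume that the zeros and poles of the $x_i$ lie on a simple normal crossings divisor $\partial=\bigcup\partial_i$. Let $\nu_i\in\mathbb Z^n$ be the column of orders of $x_1,\dots,x_n$ along $\partial_i$.

The forms $\sum u_i\,dx_i/x_i$ with $u\in L$ define a map
$$L\otimes\mathcal O_W\longrightarrow\Omega^1_W(\log\partial).$$
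Let $\mathfrak j$ be the ideal of its $r\times r$ minors. The only relation among the $dx_i/x_i$ on $X$ has coefficients $x_i\,\partial F/\partial x_i$. By the proof of Lemma 6(2), this vector does not annihilate all columns of $B$, so $\mathfrak j\ne0$.

Let $\mu_v$ be the order at $v$ of the pull-back of $\mathfrak j$ to $H$. It is finite by (∗). Put $\mu=\sum_v\mu_v$.

## 5 The Height of the Tangency Locus

The number $\mu$ counts the tangencies along $H$, including those at infinity.

**Lemma 11.** *We have $\mu=o(h)$ along a subsequence.*

*Proof.* On a fixed smooth model dominating $W$, the ideal $\mathfrak j$ defines an effective divisor $E$, and $\mu=E\cdot H$. Write $E=E_2-E_1$ with $E_1,E_2$ fixed and ample. Intersection numbers below are computed on a common smooth model.

For $u\in\mathbb Q^n$, let $D_u$ be the polar divisor of $x^u$. It is a nef $\mathbb Q$-divisor on any model where a power of $x^u$ is a morphism to $\mathbb P^1$. Let $\Theta$ be the sum of the divisors of zeros and of poles of $x_1,\dots,x_n$. Then $\Theta$ is nef, $\Theta\cdot H=h$, and comparing coefficients gives
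$$D_u\le D_{u'}+|u-u'|_\infty\,\Theta. \tag{2}$$

Choose rational bases $u_1,\dots,u_r$ of $L$ that converge, along a subsequence, to an orthonormal family. Put $D_N=\sum_i D_{u_i}$. We claim that
$$D_N^r\cdot E=0. \tag{3}$$
Indeed, $D_N^r$ is a multiple of the class of a general fibre of the map to $(\mathbb P^1)^r$ given by powers of the $x^{u_i}$. Suppose that a prime divisor $E_0$ dominates $(\mathbb P^1)^r$. These powers are then units along $E_0$ with algebraically independent residues. So their logarithmic differentials are independent in the fibre of $\Omega^1(\log E_0)$ at the generic point of $E_0$.

Logarithmic forms on $W$ pull back to logarithmic forms along $E_0$. The differentials are therefore also independent in the fibre of the pull-back of $\Omega^1_W(\log\partial)$. Thus $E_0$ is not a component of $E$, which proves (3).

Fix $0<\varepsilon<1$. For small $\delta>0$, choose fixed rational vectors $u_i'$ within $\delta$ of the limits of the $u_i$, and put $D=\sum_i D_{u_i'}$. For large $N$ we have
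$$D\cdot H\le C\delta h,\qquad D^r\cdot E\le C\delta,\qquad D^r\cdot\Theta\ge c, \tag{4}$$
with $c,C$ independent of $\delta$. We justify these in turn.

- The first inequality holds because $u_i\ell_v=0$ for every $v$.
- By (2), the difference $D-D_N$ lies between $\pm C\delta\Theta$, and $D,D_N\le C\Theta$. Hence $|(D^r-D_N^r)\cdot E_j|\le C\delta$ for $j=1,2$. Together with (3), this gives the second inequality.
- The number $D^r\cdot\Theta$ is the normalised mixed volume of $r$ copies of $\sum_i[0,u_i']$, the cube $[-1,1]^n$, and the Newton polytope of $F$ [6, §5.4]. The last polytope has dimension $n$, which gives the third inequality.

We now use Siu's inequality [10, Theorem 2.2.15]: if $P,Q$ are nef $\mathbb Q$-divisors in dimension $r+1$ and $P^{r+1}>(r+1)P^r\cdot Q$, then $P-Q$ is big. Take $P=\lambda D+\varepsilon\Theta+E_1$ and $Q=E_2$, with $\lambda\ge1$ and $\varepsilon$ rational. Expanding, and using $D^{r+1}\ge0$, we get
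$$P^{r+1}-(r+1)P^r\cdot Q\ \ge\ (r+1)\lambda^r(c\varepsilon-C\delta)-C\lambda^{r-1}.$$
Choose $\lambda$ large in terms of $\varepsilon$, and then $\delta$ small in terms of $\varepsilon/\lambda$. The right-hand side is then positive.

So a multiple of $\lambda D+\varepsilon\Theta-E$ is linearly equivalent to a fixed effective divisor. By (∗), this divisor meets $H$ non-negatively for large $N$. Therefore
$$\mu\le\varepsilon h+\lambda D\cdot H\le2\varepsilon h.$$
Since $\varepsilon$ was arbitrary, the lemma follows. ∎

## 6 Deforming a Factor

For each place $v$, choose formal coordinates $y_1,\dots,y_{n-1}$ on $W$ at the centre of $v$. We take $\partial$ to be given there by $y_1\cdots y_\kappa=0$, where possibly $\kappa=0$, and number the components of $\partial$ accordingly. Let $\xi_i\in K_v$ be the value of $y_i$ on $H$. Then $|\xi_i|_v<1$ for all $i$, and $\xi_i\ne0$ for $i\le\kappa$ by (∗). Moreover,
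$$\ell_v=\sum_{i\le\kappa}v(\xi_i)\,\nu_i. \tag{5}$$

### 6.1 Choosing a direction

**Lemma 12.** *Along a subsequence there are a non-zero $w\in\mathbb Z^n$ and $\eta>0$, both independent of $N$, and a set $\mathcal S$ of places with $\sum_{v\in\mathcal S}|\ell_v|\ge ch$, such that for each $v\in\mathcal S$:*

1. *$\mu_v<\eta|\ell_v|/4$;*
2. *$w=\sum_{i\le\kappa}\omega_i\nu_i$ for some integers $|\omega_i|\le C$, with $\omega_i=0$ unless $v(\xi_i)\ge\eta|\ell_v|$.*

*Proof.* Since $F(t^B)=0$ in $K$, two of its terms have the same valuation at $v$. So $(v(t_1),v(t_2))$ is orthogonal to one of boundedly many non-zero vectors, and the non-zero $\ell_v$ lie on boundedly many rays. One of these rays carries a set $\mathcal S_0$ of places with $\sum_{v\in\mathcal S_0}|\ell_v|\ge ch$. Along a subsequence, its unit vector converges to some $\ell_\infty$.

Consider the finitely many subspaces spanned by subsets of the vectors $\nu_i$. For $v\in\mathcal S_0$, put
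$$I_v=\{i\le\kappa:v(\xi_i)\ge\eta|\ell_v|\}.$$
By (5), the vector $\ell_v/|\ell_v|$ is within $C\eta$ of the span of $\{\nu_i:i\in I_v\}$. If $\eta$ is small and $N$ is large, this span must contain $\ell_\infty$.

The intersection of all our subspaces that contain $\ell_\infty$ is rational and non-zero. Choose a non-zero integer vector $w$ in it. After replacing $w$ by a multiple, it is an integer combination of every subset of the $\nu_i$ whose span contains $\ell_\infty$. This gives (2).

Finally, remove from $\mathcal S_0$ the places that violate (1). Their total weight is at most $4\mu/\eta$, which is $o(h)$ by Lemma 11. ∎

Let $\Phi(x,s)=\sum_{i=0}^bF_i(x)s^i$ be $F(x\,s^w)$ multiplied by a power of $s$, normalised so that $F_0F_b\ne0$. Here $b\ge1$, since the Newton polytope of $F$ has dimension $n$.

**Lemma 13.** *For large $N$ we have $\Phi(t^B,s)=\psi(t)\varphi(t,s)$, where $\psi^\flat=1$ and $\varphi$ is irreducible in $\mathbb C[t^{\pm1}][s]$.*

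*Proof.* For each $e\geq1$, the homomorphism $(x,s)\mapsto x^es^w$ is surjective. It is therefore a projection with connected kernel followed by an isogeny. Since $F$ is stable, $\Phi(x^e,s)$ is irreducible.

Choose $\beta\in\mathbb Z^{2\times1}$ such that $\alpha=B\beta$ is $N$-free. By Theorem 7, $\Phi(\tau^\alpha,s)$ is irreducible over $\mathbb C(\tau)$, and it still has degree $b$ in $s$. Hence $\Phi(t^B,s)$ is irreducible over $\mathbb C(t)$.

Let $\psi$ be its content. The $F_i$ have no common factor, so $\psi^\flat=1$ by Lemma 6(1). ∎

It follows that $gg'$ divides $\varphi(t,1)$, and by Lemma 6(2) the factor $g$ occurs only once. So the local ring of the integral surface $\{\varphi=0\}$ along $\{g=0,\ s=1\}$ is a discrete valuation ring. It has uniformiser $s-1$ and residue field $K$.

A polynomial $G(t,s)$ not divisible by $\varphi$ thus has an order $j=\operatorname{ord}G$ and a leading coefficient $\operatorname{lc}G\in K^*$. The latter is the residue of $G/(s-1)^j$.

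Call $t(s)\in K_v[[s-1]]^2$ a *deformation* if $t(1)=t$ and $F(t(s)^Bs^w)=0$. A deformation induces a local homomorphism from the valuation ring to $K_v[[s-1]]$. Hence, for any deformation,
$$G(t(s),s)=\operatorname{lc}G\cdot(s-1)^j+O\big((s-1)^{j+1}\big). \tag{6}$$

### 6.2 Local estimates

For $v\in\mathcal S$, put $\rho_v=\eta|\ell_v|/(2C)$, with $C$ as in Lemma 12. We say that $G$ has *type $(p,q)$* if its exponents in $t$ lie in $p\Pi$ and its exponents in $s$ lie in $[0,q]$.

**Lemma 14.** *Let $G$ have type $(p,q)$ and order $j$. Then*
$$\log|\operatorname{lc}G|_v\le p\log\|t\|_v+2j\mu_v\quad\text{for every }v, \tag{7}$$
$$\log|\operatorname{lc}G|_v\le p\log\|t\|_v-\tfrac12(j-q)\rho_v\quad\text{for }v\in\mathcal S. \tag{8}$$

*Proof.* In the chosen coordinates,
$$x(y)=x_0\prod_{i\le\kappa}y_i^{\nu_i}\cdot\exp U(y),$$
where $x_0$ is constant and $U\in\mathbb C[[y]]^n$ has no constant term. Define $y(z)$ by $y_i=\xi_i\exp(z_i)$ for $i\le\kappa$, and $y_i=\xi_i+z_i$ for $i>\kappa$. Then
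$$x(y(z))=t^B\exp\Psi(z),\qquad \Psi(z)=U(y(z))-U(\xi)+\sum_{i\le\kappa}z_i\nu_i .$$
The series $\Psi$ has coefficients of absolute value at most $1$, and $\Psi(0)=0$.

Let $Q$ be a complex matrix whose rows form a basis of $L$, so that its kernel is the column space of $B$. By the definition of $\mathfrak j$, the linear part of $Q\Psi$ has an $r\times r$ submatrix $J$ with $\Delta:=|\det J|_v=\exp(-\mu_v)$.

Let $\mathcal B$ be the Banach algebra of analytic functions of $s$ over $K_v$ on a closed disc or annulus containing $1$. We use the following form of Hensel's lemma.

> **(H)** Suppose that all coefficients of $\Xi\in\mathcal B[[z]]^n$ vanish at $s=1$ and have norm at most $\theta<\Delta^2$. Then there are $z\in\mathcal B^{n-1}$ and $\zeta\in\mathcal B^2$, of norm less than $1$ and vanishing at $s=1$, such that $\Psi(z)+\Xi(z)=B\zeta$.

To prove (H), set to zero the variable that does not occur in $J$. The map
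$$z\longmapsto z-J^{-1}Q\big(\Psi(z)+\Xi(z)\big)$$
preserves the ball of radius $\theta/\Delta$ and preserves vanishing at $s=1$. On that ball it has Lipschitz constant at most $\theta/\Delta^2<1$. At its fixed point, $\Psi+\Xi$ lies in the kernel of $Q$. Applying a complex left inverse of $B$ gives $\zeta$.

*An arbitrary place.* Take the disc $|s-1|\le\theta<\Delta^2$ and $\Xi=-w\log s$. By (H),
$$x(y(z))=(t\exp\zeta)^Bs^w,$$
so $t(s)=t\exp\zeta(s)$ is a deformation. The coordinates of $\exp\zeta$ and their inverses have norm $1$. Hence $G(t(s),s)$ has norm at most $\|t\|_v^p$ on the disc. Cauchy's inequality and (6) give $|\operatorname{lc}G|_v\le\|t\|_v^p\,\theta^{-j}$. Letting $\theta\to\Delta^2$ proves (7).

*A place in $\mathcal S$.* Take the annulus $\exp(-\rho_v)\le|s|\le\exp(\rho_v)$, and put $\theta=\exp(-\eta|\ell_v|/2)$. By Lemma 12(1), $\theta<\Delta^2$.

Let $y^*(z)$ be obtained from $y(z)$ by replacing $\xi_i$ with $\xi_is^{\omega_i}$ for $i\le\kappa$. Whenever $\omega_i\ne0$, both $\xi_i$ and $\xi_is^{\omega_i}$ have norm at most $\theta$, by Lemma 12(2). Therefore
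$$\Xi(z)=U(y^*(z))-U(y(z))$$
satisfies the hypothesis of (H). Since $w=\sum\omega_i\nu_i$, we have
$$x(y^*(z))=t^Bs^w\exp\big(\Psi(z)+\Xi(z)\big).$$
So (H) again gives a deformation $t(s)=t\exp\zeta(s)$, which is now analytic on the whole annulus.

Write $G(t(s),s)=(s-1)^jG_1(s)$ with $G_1\in\mathcal B$. On the outer circle, the Gauss norm of $G_1$ is at most $\|t\|_v^p\exp((q-j)\rho_v)$. On the inner circle it is at most $\|t\|_v^p$. The logarithm of the Gauss norm is a convex function of the logarithm of the radius. Hence
$$|\operatorname{lc}G|_v=|G_1(1)|_v\le\|t\|_v^p\exp\big((q-j)\rho_v/2\big),$$
which is (8). ∎

### 6.3 The auxiliary polynomial

*Proof of Lemma 10.* By Lemma 12 and (1), there is $c_0>0$, independent of $N$, such that $\sum_{v\in\mathcal S}\rho_v\ge c_0a$. Fix an even integer $\sigma>8/c_0$. By Lemma 11 and (1), we can fix $N$ so large that
$$\mu\le c_0a/24\qquad\text{and}\qquad 9\sigma\mu<a. \tag{9}$$
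Put $q=\sigma p$ and let $p\to\infty$. Implied constants may now depend on $N$ and $\sigma$.

Let $\mathcal V$ be the space of polynomials of type $(p,q)$, taken modulo $\varphi$. We first bound its dimension from below. The curve $\{gg'=0\}$ has degree at least $2a$ in the embedding given by $\Pi$. By its Hilbert polynomial, there are at least $2ap-O(1)$ polynomials $G_i(t)$, supported in $p\Pi$, that are linearly independent modulo $gg'$.

The products $s^lG_i$, for $0\le l\le q$, are linearly independent modulo $\varphi$. Indeed, given a non-trivial relation, we may cancel any common factor $s-1$ from its coefficients and then set $s=1$. This gives a non-trivial relation among the $G_i$ modulo $gg'$. Therefore
$$\dim\mathcal V\ge2apq-O(p).$$

Next, filter $\mathcal V$ by order. Taking leading coefficients embeds the $j$-th graded piece in the space of functions on $H$ that satisfy (7). This is the Riemann–Roch space of a divisor of degree $ap+2j\mu$, so it has dimension at most $ap+2j\mu+1$. The pieces with $j<3q/2$ thus have total dimension at most
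$$\tfrac32apq+\tfrac94q^2\mu+O(p)\ \le\ \tfrac74apq+O(p),$$
where we used (9). So for large $p$ there is a non-zero $G\in\mathcal V$ whose order $j$ is at least $3q/2$.

Apply the product formula to $\operatorname{lc}G\neq0$, using (8) on $\mathcal S$ and (7) elsewhere. Since $j-q\ge j/3$, we obtain
$$0\ \le\ ap+2j\mu-\frac j6\,c_0a\ \le\ a\Big(p-\frac{c_0j}{12}\Big)\ \le\ ap\Big(1-\frac{c_0\sigma}8\Big)\ <\ 0 .$$
This contradiction proves Lemma 10, and with it Theorem 2 and Corollary 3. ∎

## A Additional Material for Section 2

*Proof of Lemma 4 (see also [11]).* We may assume that $F$ is irreducible and non-binomial. Only finitely many Newton polytopes occur. After a unimodular change of coordinates, $F$ involves only $m\ge2$ variables and its polytope $\Sigma$ has dimension $m$.

Suppose that $F$ has $\rho$ factors in $\mathbb C[\frac1l\mathbb Z^m]$. They are distinct, and are permuted transitively by the characters of $\frac1l\mathbb Z^m/\mathbb Z^m$. Each therefore has Newton polytope a translate of $\Sigma/\rho$, and is an eigenvector for a subgroup of index $\rho$. After multiplication by a monomial, its support lies in a lattice containing $\mathbb Z^m$ with index $\rho$. Comparing volumes gives
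$$\frac{\operatorname{vol}\Sigma}{\rho^m}\ge\frac1{m!\,\rho},$$
so $\rho\le m!\operatorname{vol}\Sigma$.

Let $e$ be divisible by all positive integers up to this bound. For every multiple $l$ of $e$, the factors already lie in $\mathbb C[\frac1e\mathbb Z^m]$, up to monomials. Every finite-index overlattice is contained in some $\frac1l\mathbb Z^n$, so these factors are stable. ∎

*Proof of Lemma 6(3).* Suppose that $f=P(t^B)$ is a product of binomials. Grouping them by direction, write $f=f_1\cdots f_l$, where the Newton polytopes of the $f_i$ are pairwise non-parallel segments. By hypothesis $l\ge2$.

Take a linear form that vanishes on the $i$-th direction and on no other. The corresponding initial form of $f$ is a unit times $f_i$. Hence $f_i=P_i(t^B)$ up to a unit, where $P_i$ is a subsum of $P$ with at least two terms. In particular, $l$ is bounded in terms of $n$ and $d$.

Divide each of $P,P_1,\dots,P_l$ by the term whose specialisation has the lexicographically least exponent. Then $P-P_1\cdots P_l$ has bounded degree and specialises to zero. For $R$ large it is itself zero, which contradicts the irreducibility of $P$. ∎
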